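\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\II}{\mathcal I}
\newcommand{\HH}{\mathsf H}
\newcommand{\jet}{\mathbf j}
\newcommand{\iii}{\mathtt i}
\newcommand{\jjj}{\mathtt j}
\newcommand{\kkk}{\mathtt k}
\newcommand{\fii}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimh}{\dim_{\mathrm H}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Intervals in projections of planar self-conformal sets}
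\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marstrand's theorems describe the projections and slices of a planar set in almost every direction. We show that for the attractor $X$ of a holomorphic iterated function system they hold in every direction, with open sets in place of sets of positive measure, provided that no choice of coordinates makes the system M\"obius. Neither separation nor genericity is assumed. If $\dimh(X)>1$, then every orthogonal projection of $X$, and every image of $X$ under a real-valued $\mathcal C^1$ submersion, is the closure of its interior. Moreover, for every $\tau<\dimh(X)-1$ and every direction there is a strip in which every Lipschitz graph of small slope meets $X$ in dimension at least $\tau$. In particular, all projections of a quadratic Cantor Julia set contain intervals if and only if its dimension exceeds one. The proof uses the Schwarzian dual system to show that slowly growing blow-ups of suitable projected measures are multiples of Lebesgue measure.
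\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Projections and slices in prescribed directions}

A \emph{planar conformal iterated function system} is a finite tuple $\Phi=(\fii_i)_{i\in\II}$ of maps, holomorphic near the closure of a bounded domain $\Omega\subset\C$, such that $\fii_i(\overline\Omega)\subset\Omega$ and $0<|\fii_i'|<1$ on $\overline\Omega$. Its \emph{self-conformal set} is the nonempty compact set $X$ with $X=\bigcup_i\fii_i(X)$. The pieces may overlap arbitrarily.

Suppose that $\dimh(X)>1$. By Marstrand \cite{Marstrand}, in almost every direction the projection of $X$ has positive length, and a set of lines of positive measure meets $X$ in dimension close to $\dimh(X)-1$. For general compact sets, there can be exceptional directions, and all projections can have empty interior. For sets generated by non-linear dynamics one expects neither to happen.

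Exceptional directions were first ruled out at the level of dimension, by Peres and Shmerkin \cite{PS} and Hochman and Shmerkin \cite{HS} for self-similar sets with dense rotations, and by Bruce and Jin \cite{BJ} and B\'ar\'any, K\"aenm\"aki, Py\"or\"al\"a, and Wu \cite{BKPW} for self-conformal sets. Recently Algom, Rodriguez Hertz, and Wang \cite[Theorem~1.2]{ARW} reached positive length. They proved that if $\Phi$ is not conjugate to a self-similar system, then every projection of a self-conformal measure of dimension greater than one is absolutely continuous.

Finding an interval is a problem of a different kind, since no line in a whole strip may miss $X$. At the sharp dimension threshold, the known results rely on randomness or on perturbation. Rams and Simon \cite{RS} found intervals in all projections of fractal percolation. Moreira and Yoccoz \cite{MY} found them in sums of generic pairs of regular Cantor sets, which settled a conjecture of Palis. We prove such a statement for every planar system outside one algebraic class.

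\subsection{The Schwarzian and the dual system}

The Schwarzian derivative $S_f=(f''/f')'-\frac12(f''/f')^2$ vanishes exactly on M\"obius maps and satisfies
\begin{equation}\label{eq:chain}
 S_{g\circ f}=(S_g\circ f)(f')^2+S_f.
\end{equation}
Building on B\'ar\'any, Kolossv\'ary, and Troscheit \cite{BKT}, K\"aenm\"aki \cite{K} attaches to $\Phi$ the \emph{dual system} of contractions $h\mapsto(h\circ\fii_i)(\fii_i')^2+S_{\fii_i}$, which act on holomorphic functions. Its attractor consists of the limits
\[
 S_\theta=\lim_{n\to\infty}S_{\fii_{i_n}\circ\cdots\circ\fii_{i_1}}
\]
along left-infinite words $\theta=\cdots i_2i_1$. He shows that separation of these functions implies exponential separation of $\Phi$, and that on Jordan domains it is a generic property.

We need only that the functions $S_\theta$ are not all equal. If they are, we say that $\Phi$ is \emph{of M\"obius type}. For simply connected $\Omega$, this means that there is a locally injective meromorphic function $h$ such that $h\circ\fii_i=M_i\circ h$ for some M\"obius maps $M_i$. For instance, a system containing both a M\"obius map and a map that is not M\"obius is not of M\"obius type.

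\subsection{Stable slices}

Our first main result says that $X$ blocks an open family of curves in every direction. Write $\|f\|_{\mathrm{Lip}}$ for the sum of $\sup|f|$ and the Lipschitz constant of $f$.

\begin{theorem}\label{thm:main}
Let $\Phi$ be a planar conformal iterated function system which is not of M\"obius type, and let $0<\tau<\dimh(X)-1$. Then there is $\eta>0$ with the following property. For every orthogonal projection $\pi\colon\C\to\R$ there is an interval $E$ of length $\eta$ such that
\[
 \dimh\bigl(X\cap F^{-1}(y)\bigr)\ge\tau
\]
for all $y\in E$ and all $F\colon X\to\R$ with $\|F-\pi\|_{\mathrm{Lip}}\le\eta$.
\end{theorem}

The theorem is proved in Section~\ref{sec:proofs}. The bound $\dimh(X)-1$ cannot be raised, because almost every level set of a Lipschitz function on $X$ has at most this dimension \cite[Theorem~7.7]{Mattila}.

\subsection{Consequences for projections}

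The proof is uniform over the pieces of $X$, and this gives our second main result.

\begin{theorem}\label{thm:image}
Let $\Phi$ be a planar conformal iterated function system which is not of M\"obius type, and suppose that $\dimh(X)>1$. Let $F\colon X\to\R$ be continuous, and suppose that near each point of a dense subset of $X$ it extends to a $\mathcal C^1$ function with nonzero gradient. Then $F(X)$ is the closure of its interior, and
\[
 \dimh\bigl(X\cap F^{-1}(y)\bigr)\ge\dimh(X)-1
\]
for a residual set of $y\in F(X)$.
\end{theorem}

This covers every orthogonal projection, and also the pinned distance set $\{|z-x|:z\in X\}$ for every $x\in\C$. For quadratic Cantor Julia sets the hypothesis on the type is automatic, and dimension alone decides the outcome.

\begin{theorem}\label{thm:julia}
Let $J$ be the Julia set of $z^2+c$, where $c$ lies outside the Mandelbrot set. If $\dimh(J)>1$, then every orthogonal projection of $J$ is the closure of its interior. If $\dimh(J)\le1$, then almost every orthogonal projection of $J$ has zero length.
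\end{theorem}

Example~\ref{ex:corner} shows that the hypothesis on the type cannot simply be dropped. We do not settle the case of systems that are of M\"obius type but not conjugate to self-similar ones; see Question~\ref{q:mobius}.

\subsection{Method and organization of the paper}

Pull a line back by a long composition of generators. The derivative of the curvature of the resulting curve is a real component of the Schwarzian. After the preliminaries of Section~\ref{sec:regular}, we show in Section~\ref{sec:dual} that on a subsystem of almost full dimension this number almost determines the composition. The entropy argument there follows the pattern of Hochman \cite{H}, B\'ar\'any, Hochman, and Rapaport \cite{BHR}, and Ren and Shen \cite{RenShen}. The passage to all directions uses equidistribution of rotations, as in \cite{PS,HS}.

Section~\ref{sec:blowup} contains the main step. A thin strip meets exponentially many pieces of $X$, and the pulled-back curves tell these pieces apart. Some two of the curves must then lie at any prescribed small distance from each other, relative to the width of the strip. A martingale argument shows that both see the same distribution of mass across the strip, and this forces blow-ups to be flat. The use of polynomially diverging nearby orbits goes back to Ratner \cite{Ratner}, and the combination of a drift with martingale convergence to Benoist and Quint \cite{BQ}. In Section~\ref{sec:slices} we propagate flatness from each scale to the next, as in De Giorgi's regularity theory for minimal surfaces, and deduce the three theorems.

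\section{Regular systems}\label{sec:regular}

In this section we pass to a separated and nearly homogeneous subsystem on a disc, and then draw two consequences of not being of M\"obius type. Logarithms are to base two. The constants $c$ and $C$, and those implicit in $O(\cdot)$ and $\asymp$, may depend on the system under consideration.

\subsection{Charts and regular subsystems}

Let $\D$ be the open unit disc, $\T$ the unit circle, and $D=\{z:|z|\le\frac12\}$. A \emph{chart} is an injective holomorphic map $G\colon\D\to\C$, and its \emph{size} is $|G|=|G'(0)|$. Write $T_G=G''/G'$. We use the classical distortion theorems \cite{Duren} freely. The charts with $G(0)=0$ and $|G|=1$ form a compact family. For $z\in D$, the image $G(\D)$ contains the disc of radius $c|G|$ about $G(z)$, and
\begin{equation}\label{eq:koebe}
 c|G|\le|G'(z)|\le12|G|,\qquad |T_G(z)|\le C,\qquad |S_G(z)|\le11.
\end{equation}

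Let $0<\rho\le\frac1{100}$, $1<t<2$, and $0<\kappa<\frac{t-1}{100}$. A family $(\fii_i)_{i\in\II}$ of charts is \emph{$(\rho,t,\kappa)$-regular} if the sets $\fii_i(\D)$ have pairwise disjoint closures contained in $D$, and
\[
 \#\II=\rho^{-t},\qquad \rho^{1+\kappa}\le|\fii_i'|\le\rho^{1-\kappa}.
\]
For such a system we put $s=t/(1+\kappa)$, so that $1+98\kappa<s<2$. For a word $\iii=i_1\cdots i_n$ and a chart $G$ we write
\[
 \fii_\iii=\fii_{i_1}\circ\cdots\circ\fii_{i_n},\quad X_\iii=\fii_\iii(X),\quad r_\iii=|\fii_\iii'(0)|,\quad S_\iii=S_{\fii_\iii},\quad G_\iii=G\circ\fii_\iii.
\]
By \eqref{eq:koebe}, we have $|G_\iii|\asymp|G|r_\iii$, and $c|G|\le|G_i|\le\frac12|G|$ for every letter $i$. The uniform self-conformal measure $\mu$ satisfies
\begin{equation}\label{eq:mass}
 \mu(X_\iii)=\rho^{t|\iii|}\le\inf|\fii_\iii'|^s,
\end{equation}
and hence $\dimh(X)\ge s>1$. A \emph{subsystem} of $\Phi$ is a finite family of compositions of its generators.

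\begin{lemma}\label{lem:regular}
Let $\Phi$ be a planar conformal iterated function system which is not of M\"obius type, let $1<t<\dimh(X)$, and let $0<\kappa<\frac{t-1}{100}$. After an affine change of coordinates, all compositions of the generators are charts, and for some $\rho$ there is a $(\rho,t,\kappa)$-regular subsystem which is not of M\"obius type.
\end{lemma}

\begin{proof}
The compositions have bounded distortion, the diameter of $\fii_\iii(\overline\Omega)$ is $O(\sup|\fii_\iii'|)$, and all compositions are injective on a sufficiently small disc centered at a point of $X$; see \cite[Section~3]{K}. Normalize this disc to be $\D$.

The set $X\cap\frac14\D$ contains a locally bi-Lipschitz image of $X$, so its dimension exceeds $t$. Fix a large constant $A$, and let $\rho$ be small with $\rho^{-t}$ an integer. Then $X\cap\frac14\D$ contains $\rho^{-t}$ points at mutual distances at least $A\rho$. Each of them lies in some $\fii_\iii(X)$ with $|\fii_\iii'|\asymp\rho$. The corresponding sets $\fii_\iii(\overline\Omega)$ are disjoint and contained in $D$, so these words form a regular subsystem.

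Suppose that this subsystem is of M\"obius type. By the identity theorem, the dual maps of all its words fix the same function $S$ on $\Omega$. The dual map of some letter $i$ of $\Phi$ does not fix $S$. Replace one word $\iii$ of the subsystem by $\iii i$. For small $\rho$ the new subsystem is still regular, and its dual maps have no common fixed point.
\end{proof}

\subsection{Multipliers and first jets}

In this subsection $\Phi$ is regular and not of M\"obius type. We use three observations.
\begin{itemize}
\item A nonempty relatively closed subset of $\D$ which every generator maps into itself contains $X$.
\item Since $\dimh(X)>1$, a real-analytic function on $\D$ which vanishes on $X$ vanishes identically.
\item There is no locally injective holomorphic $h$ on $\D$ such that each $h\circ\fii_i$ is an affine function of $h$. Indeed, \eqref{eq:chain} would give $S_\theta=S_h$ for all $\theta$.
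\end{itemize}
Let $z_\iii$ be the fixed point of $\fii_\iii$, and let $\lambda_\iii=\fii_\iii'(z_\iii)$.

\begin{lemma}\label{lem:multiplier}
For every integer $q\ge1$ there is a word $\iii$ such that $\lambda_\iii^q\notin(0,\infty)$.
\end{lemma}

\begin{proof}
Suppose not. Fix a letter $a$, and let $h=\lim_n\lambda_a^{-n}(\fii_a^n-z_a)$ be the Koenigs map of $\fii_a$. For every word $\iii$, the fixed point of $\fii_\iii\circ\fii_a^n$ tends to $\fii_\iii(z_a)$, and its multiplier divided by $\lambda_a^n$ tends to $(h\circ\fii_\iii)'(z_a)$. The $q$-th power of this number is therefore positive. Comparing the words $i\iii$ and $\iii$, we see that $((h\circ\fii_i)'/h')^q$ is real at every point $\fii_\iii(z_a)$, and hence on $X$. It is thus constant for each $i$, which contradicts the third observation.
\end{proof}

The next lemma provides the non-degeneracy needed for the entropy argument.

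\begin{lemma}\label{lem:span}
For every $z\in\D$, the vectors $(S_\theta(z),S_\theta'(z))$ lie in no real affine hyperplane of $\C^2$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of all differences $S_\theta-S_{\theta'}$, and let $V_z$ be the real span of $\{(B(z),B'(z)):B\in\mathcal B\}$. The set $\mathcal B$ is invariant under $B\mapsto(B\circ\fii_\iii)(\fii_\iii')^2$. Hence $A_\iii(z)V_{\fii_\iii(z)}\subseteq V_z$, where $A_\iii(z)$ is a triangular complex matrix with diagonal entries $\fii_\iii'(z)^2$ and $\fii_\iii'(z)^3$. The set where $\dim V_z$ is not maximal is thus closed and invariant under the generators. It lies in the zero set of a nonzero real-analytic minor, so it is empty. Therefore $\dim V_z$ is constant, and the inclusion is an equality.

By Lemma~\ref{lem:multiplier} with $q=12$, there is a word $\iii$ such that $\lambda_\iii^2$, $\lambda_\iii^3$, and their conjugates are four distinct numbers. Multiplication by the imaginary unit is then a real polynomial in $A_\iii(z_\iii)$. So $V_z$ is a complex subspace for $z=z_\iii$, and hence for every $z$ in the orbit of $z_\iii$.

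Suppose that $V_z\ne\C^2$. Then all Wronskians $B_1B_2'-B_1'B_2$ of elements of $\mathcal B$ vanish on this orbit, and thus identically. So $\mathcal B$ consists of multiples of a single function $B\not\equiv0$, and $(B\circ\fii_i)(\fii_i')^2=c_iB$ for some constants $c_i\ne0$. The zero set of $B$ is invariant and therefore empty. A primitive of $\sqrt B$ now contradicts the third observation.
\end{proof}

\section{Near separation of the dual system}\label{sec:dual}

We now show that a real component of the Schwarzian almost determines the word. Section~\ref{sec:entropy} proves this in the sense of entropy, and Section~\ref{sec:mult} converts it into a bound valid at every point and in every direction.

Let $\Phi$ be regular. For $x=(z,e)\in D\times\T$, a finite word $\iii$, and a finite or left-infinite word $\theta$, put
\[
 \iii x=\Bigl(\fii_\iii(z),\,e\frac{\fii_\iii'(z)}{|\fii_\iii'(z)|}\Bigr)\qquad\text{and}\qquad\sigma_\theta(x)=\im\bigl(e^2S_\theta(z)\bigr).
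\]
Then $|\sigma_\theta|\le11$ and, by \eqref{eq:chain},
\begin{equation}\label{eq:cocycle}
 \sigma_{\theta\iii}(x)=\sigma_\iii(x)+|\fii_\iii'(z)|^2\sigma_\theta(\iii x).
\end{equation}
We define the \emph{multiplicity} of $\Phi$ to be
\[
 \max_{x=(z,e)\in D\times\T}\ \max_{b\in\R}\ \#\bigl\{i\in\II:|\sigma_i(x)-b|\le12|\fii_i'(z)|^2\bigr\}.
\]

\subsection{Entropy of the Schwarzian cocycle}\label{sec:entropy}

Write $\HH_n$ for the Shannon entropy of a measure or a random vector with respect to the dyadic cubes of side $2^{-n}$. We use the following form of Hochman's inverse theorem \cite[Theorem~2.7]{H}.

\begin{theorem}\label{thm:inverse}
For every $\eps>0$, every integer $m\ge1$, and every bounded interval, there is $\delta>0$ such that the following holds for all large $n$. Let $\nu_1,\nu_2$ be probability measures on that interval with $\HH_n(\nu_1*\nu_2)\le\HH_n(\nu_1)+\delta n$. Then all but $\eps n$ of the integers $1\le k\le n$ satisfy
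\[
 \HH_{k+m}(\nu_1)-\HH_k(\nu_1)\ge(1-\eps)m\quad\text{or}\quad\HH_{k+m}(\nu_2)-\HH_k(\nu_2)\le\eps m.
\]
\end{theorem}

Let $\theta$ have independent uniformly distributed letters, let $\omega_x$ be the law of $\sigma_\theta(x)$, and put $\beta_n=\inf_x\HH_n(\omega_x)$. Condition on the shortest suffix $\iii$ of $\theta$ with $|\fii_\iii'(z)|^2\le2^{-k}$. By \eqref{eq:cocycle}, this writes $\omega_x$ as an average of affine copies of the measures $\omega_{\iii x}$, with ratios comparable to $2^{-k}$. Concavity of conditional entropy gives
\begin{equation}\label{eq:window}
 \HH_{k+m}(\omega_x)-\HH_k(\omega_x)\ge\beta_m-C
\end{equation}
for all $x$, $k$, and $m$. By superadditivity, the limit $\beta=\lim_n\beta_n/n$ exists.

\begin{proposition}\label{prop:entropy}
If $\Phi$ is regular and not of M\"obius type, then $\beta\ge s/2$.
\end{proposition}

\begin{proof}
Suppose that $\beta<s/2$, so that in particular $\beta<1$. We first show that for any points $x_j$ and any uniformly compactly supported probability measures $\nu_j$, as $j\to\infty$ along a subsequence,
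\begin{equation}\label{eq:gain}
 \HH_j(\omega_{x_j}*\nu_j)\le\beta j+o(j)\quad\Longrightarrow\quad\HH_j(\nu_j)=o(j).
\end{equation}
Convolution lowers entropy by at most a constant. The hypothesis therefore gives $\HH_j(\omega_{x_j})=\beta j+o(j)$, and Theorem~\ref{thm:inverse} applies for any fixed $\eps$ and $m$. The numbers $\frac1m(\HH_{k+m}-\HH_k)(\omega_{x_j})$, $k\le j$, have average $\beta+o(1)$. By \eqref{eq:window}, each is at least $\beta-\eps$ when $m$ is large. Since $\beta<1$, the first alternative of the theorem holds for only $O(\eps j)$ values of $k$. Hence $\HH_j(\nu_j)=O(\eps j)$, which proves \eqref{eq:gain}.

Let $n$ be a large power of two, and choose $x=(z,e)$ with $\HH_{2n}(\omega_x)\le\beta_{2n}+1$. By \eqref{eq:window},
\begin{equation}\label{eq:linear}
 \HH_k(\omega_x)=\beta k+o(n)\qquad\text{uniformly for }0\le k\le2n.
\end{equation}
Write $\theta=\theta'\iii$, where $\iii$ is the shortest suffix with $|\fii_\iii'(z)|^2\le2^{-n}$, and put
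\[
 \xi=(\xi_0,\xi_1,\xi_2)=\bigl(2^n\sigma_\iii(x),\,2^ne^2\fii_\iii'(z)^2,\,\fii_\iii(z)\bigr)\in\R\times\C^2.
\]
Then $\xi$ is independent of $\theta'$, we have $|\xi_1|\asymp1$, and
\[
 2^n\sigma_\theta(x)=\xi_0+\im\bigl(\xi_1S_{\theta'}(\xi_2)\bigr).
\]
By \eqref{eq:linear}, $\HH_0(\xi)\le\beta n+o(n)$. On the other hand, each value of $\iii$ has probability at most $2^{-sn/2}$ by \eqref{eq:mass}. Distinct values of the same length give points $\xi_2$ at distance at least $c2^{-n/2}$, and there are $O(n)$ possible lengths. Hence $\HH_n(\xi)\ge sn/2-O(\log n)$. Since also $\HH_k(\xi)-\HH_0(\xi)\le5k$ for all $k$, there is a power of two $j\in[cn,n/2]$ such that
\begin{equation}\label{eq:surplus}
 \HH_{2j}(\xi)-\HH_j(\xi)\ge cj.
\end{equation}

Condition on the dyadic cube $Q$ of side $2^{-j}$ containing $\xi$, and fix a value $\xi^Q\in Q$ of $\xi$. Condition also on the shortest suffix $\kkk$ of $\theta'$ with $|\fii_\kkk'(\xi_2^Q)|^2\le2^{-j}$. Then $S_{\theta'}-S_\kkk$ and its derivative are $O(2^{-j})$ on $D$. Taylor's formula gives
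\[
 2^n\sigma_\theta(x)=\xi_0^Q+\im\bigl(\xi_1^QS_{\theta'}(\xi_2^Q)\bigr)+\Lambda_{Q,\kkk}(\xi-\xi^Q)+O(2^{-2j}),
\]
where
\[
 \Lambda_{Q,\kkk}(v)=v_0+\im\bigl(v_1S_\kkk(\xi_2^Q)+v_2\xi_1^QS_\kkk'(\xi_2^Q)\bigr).
\]
The second and third terms of the expansion are conditionally independent. The law of the second is an affine copy of some $\omega_{x'}$, with ratio comparable to $2^{-j}$. Let $\nu_{Q,\kkk}$ be the law of the third term divided by this ratio. By concavity and \eqref{eq:linear},
\[
 \E\,\HH_j(\omega_{x'}*\nu_{Q,\kkk})\le\HH_{n+2j}(\omega_x)-\HH_{n+j}(\omega_x)+C=\beta j+o(j).
\]
Each entropy in this average is at least $\beta j-o(j)$. So \eqref{eq:gain} implies that $\E\,\HH_j(\nu_{Q,\kkk})=o(j)$.

Finally, fix $Q$ and take five independent copies of $\kkk$. By Lemma~\ref{lem:span} and the compactness of $D$, with probability at least $c$ the five functionals $\Lambda_{Q,\kkk}$ on $\R^5$ have determinant of modulus at least $c$. On this event, the five entropies $\HH_j(\nu_{Q,\kkk})$ add up to at least $\HH_{2j}(\xi\mid\xi\in Q)-C$. Averaging over $Q$ and using \eqref{eq:surplus}, we obtain $\E\,\HH_j(\nu_{Q,\kkk})\ge cj$, a contradiction.
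\end{proof}

\subsection{Subsystems of small multiplicity}\label{sec:mult}

An entropy bound tolerates exceptional words, and these depend on $x$. The next lemma lets us discard them for all $x$ at once. Let $m_\T$ be normalized arc length on $\T$.

\begin{lemma}\label{lem:uniform}
Let $\Phi$ be regular and not of M\"obius type, and let $f\colon\II^n\times D\times\T\to\R$ be continuous. Let $\iii_1,\iii_2,\ldots$ be independent and uniform in $\II^n$, and put $x_k=\iii_kx_{k-1}$. Then almost surely
\[
 \frac1\ell\sum_{k=1}^\ell f(\iii_k,x_{k-1})\to\E\int f(\iii_1,x)\,d(\mu\times m_\T)(x)
\]
uniformly in $x_0\in D\times\T$.
\end{lemma}

\begin{proof}
The measure $\mu\times m_\T$ is stationary for the chain $(x_k)$. We claim that it is the only stationary measure. The maps $x\mapsto\iii x$ are uniformly Lipschitz, so the Ces\`aro means of the Markov operator, applied to a continuous function, are equicontinuous. It therefore suffices to show that continuous invariant functions are constant.

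The $q$-th Fourier coefficient in $e$ of such a function satisfies
\[
 g(z)=\E\,\bigl(\fii_{\iii_1}'(z)/|\fii_{\iii_1}'(z)|\bigr)^q\,g(\fii_{\iii_1}(z)).
\]
If $q=0$, then iteration shows that $g$ is constant. Let $q\ne0$, and suppose that $g\not\equiv0$. At a point where $|g|$ is maximal, every term of the average equals $g(z)$. The set of such points is therefore closed and invariant, so it contains $X$. Iterating along periodic orbits gives $\lambda_\iii^{nq}>0$ for all words $\iii$, contrary to Lemma~\ref{lem:multiplier}. This proves the claim. By the ergodic theorem, the asserted convergence holds almost surely for almost every $x_0$.

For uniformity, it is enough by approximation to treat $f=g(\iii,z)e^q$ with $g$ Lipschitz. For two starting points, the distance between the $z$-coordinates decays geometrically, and the ratio of the $e$-coordinates converges geometrically. The two ergodic sums thus agree up to $O(1)$ and a unimodular factor, which is $1$ when $q=0$. When $q\ne0$ the limit is zero, so the convergence is uniform in both cases.
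\end{proof}

We call a $(\rho,t,\kappa)$-regular system \emph{good} if its multiplicity is at most $\rho^{-7\kappa}$.

\begin{theorem}\label{thm:good}
Let $\Phi$ be a planar conformal iterated function system which is not of M\"obius type, and suppose that $\dimh(X)>1$. Then, in the coordinates of Lemma~\ref{lem:regular}, $\Phi$ has good subsystems with $s$ arbitrarily close to $\dimh(X)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:regular}, we may assume that $\Phi$ is $(\rho,t,\kappa)$-regular, and it suffices to find a good subsystem with the same $\kappa$ and almost the same $t$. Let $n$ be large, and let $\varrho=\rho^{2(1-2\kappa)n}$. For $\iii\in\II^n$ put
\[
 M(\iii,x)=\#\{\jjj\in\II^n:|\sigma_\jjj(x)-\sigma_\iii(x)|\le\varrho\}.
\]
Let $\nu$ be the law of $\sigma_\iii(x)$ for uniformly distributed $\iii$, and let $k=\lfloor\log(1/\varrho)\rfloor$. By \eqref{eq:cocycle}, $\HH_k(\nu)\ge\beta_k-C$. If $Q$ is the dyadic interval of length $2^{-k}$ containing $\sigma_\iii(x)$, then $M(\iii,x)\le\rho^{-tn}\nu(3Q)$. Jensen's inequality gives $\E\log(\nu(3Q)/\nu(Q))\le\log3$. Hence, by Proposition~\ref{prop:entropy},
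\[
 \E\log M(\iii,x)\le\bigl(t-s(1-2\kappa)+o(1)\bigr)n\log(1/\rho)\le6\kappa n\log(1/\rho)
\]
for all $x$, once $n$ is large. Fix such an $n$ with $46\rho^{2(1-\kappa)n}\le\varrho$.

The function $\log M$ is upper semicontinuous, so it has a continuous majorant whose integral is less than $7\kappa n\log(1/\rho)$. By Lemma~\ref{lem:uniform}, for large $\ell$ at least half of the words $\kkk=\iii_\ell\cdots\iii_1\in\II^{n\ell}$ satisfy
\begin{equation}\label{eq:product}
 \prod_{k=1}^\ell M(\iii_k,x_{k-1})\le\rho^{-7\kappa n\ell}\qquad\text{for every }x_0.
\end{equation}
These words form a $(\rho^{n\ell},t',\kappa)$-regular subsystem, where $t'\to t$ as $\ell\to\infty$.

To bound its multiplicity, fix $x_0=(z,e)$ and $b$, and consider all $\kkk\in\II^{n\ell}$ with $|\sigma_\kkk(x_0)-b|\le12|\fii_\kkk'(z)|^2$. By \eqref{eq:cocycle}, the last block of each satisfies
\[
 |\sigma_{\iii_1}(x_0)-b|\le23|\fii_{\iii_1}'(z)|^2\le\varrho/2.
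\]
So the number of last blocks that occur is at most $M(\iii_1,x_0)$, for any $\iii_1$ that occurs. Once $\iii_1$ is fixed, the remaining word satisfies a condition of the same form at $x_1$. By induction, the reciprocals of the products in \eqref{eq:product}, summed over all these $\kkk$, add up to at most one. Hence at most $\rho^{-7\kappa n\ell}$ of these words belong to the subsystem.
\end{proof}

\begin{remark}
A family of intervals that covers no point more than $M$ times splits into $M$ families of disjoint intervals. A good system therefore contains at least $\rho^{-t+7\kappa}$ maps whose dual attractor has disjoint first-level pieces. So every system in Theorem~\ref{thm:good} has subsystems of almost full dimension that satisfy the Schwarzian hypothesis of \cite[Theorem~1.1]{K}.
\end{remark}

\section{Flatness of blow-ups}\label{sec:blowup}

Throughout this section $\Phi$ is a good system. For a chart $G$, put
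\[
 Z(G)=\mu(\{|\im G|\le1\}).
\]
Let $\alpha\in[0,1]$ be the supremum of those $a$ for which $Z(G)|G|^a$ is bounded over all charts with $|G|\ge1$. Let $\mathcal M(R)$ be the set of finite nonnegative combinations of the measures $(\im G)_*\mu$ with $|G|\ge R$. A \emph{blow-up} is a Radon measure on $\R$ which is a vague limit of measures $\nu_k\in\mathcal M(R_k)$ with $R_k\to\infty$.

\begin{theorem}\label{thm:flat}
There is $\eps\in(0,\frac12)$ such that every blow-up $\nu$ with $\nu([-r,r])=O(r^{\alpha+\eps})$ as $r\to\infty$ is a multiple of Lebesgue measure.
\end{theorem}

In Section~\ref{sec:strip} we condition $\mu$ on a strip, and in Section~\ref{sec:jets} we compare two nearby strips. Section~\ref{sec:pair} finds such a pair by counting, and Section~\ref{sec:convex} completes the proof.

\subsection{Conditioning on a strip}\label{sec:strip}

If $Z(G)>0$, let $\mu_G$ be $\mu$ conditioned on $\{|\im G|\le1\}$, and let $\nu_G=(\im G)_*\mu_G$. Then
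\begin{equation}\label{eq:doob}
 \mu_G(X_\iii)=\mu(X_\iii)Z(G_\iii)/Z(G),
\end{equation}
and $\mu_G$ conditioned on $X_\iii$ is the image of $\mu_{G_\iii}$ under $\fii_\iii$. A point drawn from $\mu_G$, with address $i_1i_2\cdots$, thus produces a Markov chain of charts $G^j=G_{i_1\cdots i_j}$, and the measures $\nu_{G^j}$ form a martingale. We write $G^{[r]}$ for the first chart in the chain of size at most $r$.

We identify a probability measure on $[-1,1]$ with its distribution function in $L^2[-1,1]$, and write $\|\cdot\|$ for the norm. This norm metrizes weak convergence.

Fix $\eps\in(0,\frac12)$. A sequence of charts $G$, whose index we suppress, is \emph{steady} if $R=|G|\to\infty$,
\begin{equation}\label{eq:steady}
 Z(G)\ge R^{-\alpha-2\eps},\qquad\text{and}\qquad\varsigma^2:=\E\|\nu_{G^{[R^\eps]}}-\nu_G\|\to0.
\end{equation}
Given an integer $\ell$, a chart $H$ in the chain of $G$ is \emph{typical} if
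\begin{enumerate}
\item[(T1)] $|H|>R^{2\eps}$,
\item[(T2)] $\E\|\nu_{H^{[R^\eps]}}-\nu_G\|\le\varsigma$, where the expectation refers to the chain started at $H$,
\item[(T3)] $\mu_H(X_\kkk)<\frac14$ for all $\kkk\in\II^\ell$.
\end{enumerate}
The strip of a steady chart carries almost the largest possible mass. The next lemma shows that this forces branching at most scales.

\begin{lemma}\label{lem:typical}
There is a constant $C_0$, independent of $\eps$, and an integer $\ell=\ell(\eps)$ with the following property. Along every steady sequence, the expected number of atypical charts in the chain up to $G^{[1]}$ is eventually at most $C_0\eps\log R$.
\end{lemma}

\begin{proof}
Sizes at least halve at each step, so (T1) fails at most $2\eps\log R+2$ times. By Markov's inequality, the probability that $G^j$ satisfies (T1) but not (T2) is at most $\varsigma$ for each $j$. These charts contribute $o(\log R)$.

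For (T3), let $a=\alpha-\eps$ and $V(H)=\log(Z(H)|H|^a)$, so that $V(H)\le C_\eps$ whenever $|H|\ge1$. Let $H$ satisfy (T1), and let $i\le\ell$. By \eqref{eq:doob},
\begin{equation}\label{eq:moment}
 \E\,2^{V(H)-V(H^i)}=\sum_{\kkk\in\II^i:\,Z(H_\kkk)>0}\mu(X_\kkk)\Bigl(\frac{|H|}{|H_\kkk|}\Bigr)^a\le C_\eps\ell.
\end{equation}
Indeed, the sizes $|H_\kkk|$ exceed one and fall into $O(\ell)$ dyadic ranges. The sets $X_\kkk$ in the sum with $|H_\kkk|\asymp r$ lie in $\{|\im H|\le Cr\}$, which has measure at most $C_\eps(r/|H|)^a$.

Put $\Delta_j=V(G^{j+\ell})-V(G^j)$, and let $N$ be the first time at which (T1) fails. For $j<N$, Jensen's inequality and \eqref{eq:moment} bound the conditional expectation of the negative part of $\Delta_j$ by $\log(1+C_\eps\ell)$. Suppose that $H=G^j$ violates (T3) at $\kkk$. With probability at least $\frac14$ the chain follows $\kkk$, and then
\[
 2^{\Delta_j}=\frac{\mu_H(X_\kkk)}{\mu(X_\kkk)}\Bigl(\frac{|H_\kkk|}{|H|}\Bigr)^a\ge cr_\kkk^{1-s}\ge2^{c_1\ell}
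\]
for large $\ell$, where $c_1=(s-1)/2$.

On the other hand, $\sum_{j<N}\Delta_j=\sum_{i<\ell}(V(G^{N+i})-V(G^i))$, and $-V(G)\le3\eps\log R$ by \eqref{eq:steady}. By \eqref{eq:moment}, the expectation of this sum is at most $3\eps\ell\log R+O_{\eps,\ell}(1)$. The expected number $Y$ of times $j<N$ at which (T3) fails therefore satisfies
\[
 \tfrac14c_1\ell Y\le3\eps\ell\log R+\log(1+C_\eps\ell)\log R+O_{\eps,\ell}(1).
\]
It remains to choose $\ell$ so large that $\log(1+C_\eps\ell)\le\eps\ell$.
\end{proof}

\subsection{Jets of level curves}\label{sec:jets}

For a chart $H$ and $z\in D$, let $e=\overline{H'(z)}/|H'(z)|$ and
\[
 \jet(H,z)=\bigl(e,\ \im(eT_H(z)),\ \im(e^2S_H(z))\bigr)\in\T\times\R^2.
\]
Up to signs, these are the direction, the curvature, and the derivative of the curvature of the level curve of $\im H$ through $z$. If $H=P\circ\fii_\kkk$ and $\jet(H,z)=(e,b_1,b_2)$, then the chain rules for $T$ and $S$ give
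\[
 \jet(P,\fii_\kkk(z))=\Bigl(e\frac{\fii_\kkk'(z)}{|\fii_\kkk'(z)|},\ \frac{b_1-\im(eT_{\fii_\kkk}(z))}{|\fii_\kkk'(z)|},\ \frac{b_2-\sigma_\kkk(z,e)}{|\fii_\kkk'(z)|^2}\Bigr).
\]
In particular,
\begin{equation}\label{eq:letter}
 |\sigma_\kkk(z,e)-b_2|\le11|\fii_\kkk'(z)|^2,
\end{equation}
and if also $\tilde H=\tilde P\circ\fii_\kkk$, then
\begin{equation}\label{eq:back}
 |\jet(P,\fii_\kkk(z))-\jet(\tilde P,\fii_\kkk(z))|\le C|\fii_\kkk'(z)|^{-2}\,|\jet(H,z)-\jet(\tilde H,z)|.
\end{equation}
When two charts end in a long common word, their strips differ by a cubic polynomial, whose size is that of the difference of the jets.

\begin{lemma}\label{lem:cubic}
Let $P,\tilde P$ be charts, let $H=P\circ\fii_\kkk$ and $\tilde H=\tilde P\circ\fii_\kkk$, and let $z\in D$. Put
\[
 L=|H'(z)|,\quad r=|\fii_\kkk'(z)|,\quad d=L|\jet(H,z)-\jet(\tilde H,z)|,\quad h=\frac{H-H(z)}{L}.
\]
Let these data vary along a sequence in which $d$ and $\im H(z)$ are bounded and
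\[
 L\to\infty,\quad Lr^3\to0,\quad|\tilde H'(z)|/L\to1,\quad\im\tilde H(z)-\im H(z)\to0.
\]
Then there are real polynomials $q$ of degree at most three, whose largest coefficient has modulus comparable to $d$, such that
\begin{equation}\label{eq:cubic}
 \im\tilde H=\im H+q(\re h)+o(1+|\im H|)\qquad\text{uniformly on }D.
\end{equation}
\end{lemma}

\begin{proof}
The map $\gamma=\tilde P\circ P^{-1}$ is univalent on a disc of radius $cL/r$ about $H(z)$, and $\tilde H=\gamma\circ H$. Write $\gamma(H(z)+w)=\sum_ja_jw^j$. The hypotheses give $a_1\to1$. By the distortion theorems, the numbers $A_j=a_jL^{j-1}/a_1$, $j\in\{2,3\}$, are $O(r^{j-1})$. For $|w|\le CL$, the terms of order at least four contribute $O(Lr^3)$, and $\gamma'=a_1+O(r)$.

At a point of $D$, write $H-H(z)=Lu+iv$ with $u,v$ real. Then $u=\re h$ is bounded, and
\[
 \im\tilde H=\im\gamma(H(z)+Lu)+v(1+o(1))=\im\tilde H(z)+q(u)+v+o(1+|v|),
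\]
where $q(u)=\sum_{j=1}^3L^j\im(a_j)u^j$. This is \eqref{eq:cubic}.

Let $\vartheta=\arg a_1$. By the chain rules, the three components of $\jet(\tilde H,z)-\jet(H,z)$ are a number of modulus comparable to $|\vartheta|$, then $2\im A_2+O(\vartheta)$, and finally $6\im(A_3-A_2^2)+O(\vartheta)$. Since $\im(A_2^2)=O(\im A_2)$, we obtain
\[
 d/L\asymp|\vartheta|+|\im A_2|+|\im A_3|\asymp\sum_{j=1}^3L^{j-1}|\im a_j|.\qedhere
\]
\end{proof}

\subsection{Two strips at a prescribed distance}\label{sec:pair}

Let $G$ belong to a steady sequence. A \emph{path} is a word $\iii$ such that $\mu_G(X_\iii)>0$ and $G_\iii$ is the first chart along $\iii$ of size at most one. Thus $|G_\iii|\asymp1$ and $\im G_\iii(0)=O(1)$. For a path $\iii=\iii'\kkk$ with $|\kkk|=k$, put
\[
 H_k(\iii)=G_{\iii'},\qquad z_k(\iii)=\fii_\kkk(0),\qquad\jet_k(\iii)=\jet(H_k(\iii),z_k(\iii)).
\]
For two paths ending in the same word $\kkk$ of length $k$, put
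\[
 d_k(\iii,\jjj)=r_\kkk^{-1}|\jet_k(\iii)-\jet_k(\jjj)|.
\]
Note that $|H_k(\iii)|\asymp r_\kkk^{-1}$. By \eqref{eq:back}, there is $C_1\ge1$ such that $d_{k+1}\le C_1d_k$ for paths that share their last $k+1$ letters.

We will require paths to share about $\frac75k$ letters. The reason is the following estimate. If $\frac75k\le m\le\frac75k+3$, and $\kkk'\kkk$ is a word of length $m$ with $|\kkk|=k$, then regularity and $\kappa<\frac1{100}$ give
\begin{equation}\label{eq:sevenfifths}
 r_{\kkk'}^3/r_\kkk\le C\rho^{k/10}\qquad\text{and}\qquad r_\kkk/r_{\kkk'}^2\le C\rho^{k/10}.
\end{equation}

\begin{proposition}\label{prop:pair}
Let $\eps$ be small enough in terms of $\Phi$, and let $\delta\in(0,1)$. Then for all sufficiently late $G$ in a steady sequence, there are an integer $k$ and two paths $\iii,\jjj$ such that
\begin{enumerate}
\item $\iii$ and $\jjj$ share their last $\lceil\frac75k\rceil$ letters,
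\item $|G_\iii|-|G_\jjj|$ and $\im G_\iii(0)-\im G_\jjj(0)$ have modulus at most $1/\log R$,
\item $H_k(\iii)$ and $H_k(\jjj)$ are typical,
\item $\delta/C_1<d_k(\iii,\jjj)\le\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the set of paths along which at most $2C_0\eps\log R$ charts are atypical. By Lemma~\ref{lem:typical}, it has probability at least $\frac12$. By \eqref{eq:mass}, \eqref{eq:doob}, and \eqref{eq:steady}, a single path has probability at most $CR^{-s+1+2\eps}$. So if $2\eps\le\kappa$, then
\begin{equation}\label{eq:many}
 \#\mathcal P\ge cR^{97\kappa}.
\end{equation}

Suppose that there is no pair as in the statement. We construct successively finer partitions of $\mathcal P$, indexed by $k\ge k_*$, where $k_*$ is a large constant. The paths in a cell of level $k$ will have a common length $n$, share their last $m_k=\min\{n,\lceil\frac75k\rceil\}$ letters, satisfy (2) pairwise, and have $d_k$-diameter at most $\delta$. At level $k_*$ this can be arranged with $O_\delta((\log R)^3)$ cells. A cell with $m_k=n$ is a singleton. Every other cell of level $k$ is refined in two steps.

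First, the paths in the cell for which $H_k$ is typical form one piece. By our supposition, this piece has $d_k$-diameter at most $\delta/C_1$. On the cell, $d_k$ is a multiple of the Euclidean distance between jets. So the remaining paths can be divided into at most $C_2$ pieces of $d_k$-diameter at most $\delta/C_1$, where $C_2$ depends only on $C_1$. All the pieces have $d_{k+1}$-diameter at most $\delta$.

Second, for $m=m_k,\ldots,m_{k+1}-1$ in turn, we split each piece according to the letter that precedes the last $m$ letters. By \eqref{eq:back} and \eqref{eq:sevenfifths}, the jets $\jet_m$ of the paths in a piece lie within $C\rho^{k/10}$ of one of them, say $(e,b_1,b_2)$. If $k_*$ is large, then \eqref{eq:letter} shows that every letter $i$ which occurs satisfies
\[
 |\sigma_i(z_m,e)-b_2|\le12|\fii_i'(z_m)|^2.
\]
Since $\Phi$ is good, at most $\rho^{-7\kappa}$ letters occur. This completes the construction.

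A path in $\mathcal P$ is now determined by its initial cell, its set of atypical levels, one of $C_2$ choices at each atypical level, and one of at most $\rho^{-7\kappa}$ choices for each letter. Its length satisfies $n\le\lceil\log R\rceil$ and $\rho^{-n}\le CR^{1/(1-\kappa)}$. Hence
\[
 \#\mathcal P\le O_\delta\bigl((\log R)^3\bigr)\,R^{7\kappa/(1-\kappa)}\sum_{j\le2C_0\eps\log R}\binom{\lceil\log R\rceil}{j}C_2^j.
\]
If $\eps$ is small in terms of $C_0$, $C_2$, and $\kappa$, then the sum is at most $R^\kappa$. So $\#\mathcal P\le R^{9\kappa}$ for large $R$, which contradicts \eqref{eq:many}.
\end{proof}

\subsection{Convexity of blow-ups}\label{sec:convex}

Fix $\eps$ as in Proposition~\ref{prop:pair}. The two strips found there are shifted against each other, yet they carry the same distribution up to normalization. This alone would allow exponential densities, so what we extract from it is convexity.

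\begin{lemma}\label{lem:convex}
Suppose that $\nu_G\to\nu_\infty$ along a steady sequence. Then $\int\psi''\,d\nu_\infty\ge0$ for every smooth $\psi\ge0$ with support in $(-\frac14,\frac14)$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. Take $\iii$, $\jjj$, and $k$ from Proposition~\ref{prop:pair}, and put $H=H_k(\iii)$, $\tilde H=H_k(\jjj)$, and $z=z_k(\iii)$. By symmetry we may assume that $Z(\tilde H)\le Z(H)$. By (T1), we have $k\to\infty$. Moreover,
\[
 H(z)=G_\iii(0),\qquad\tilde H(z)=G_\jjj(0),\qquad|\tilde H'(z)/H'(z)|=|G_\jjj|/|G_\iii|.
\]
Together with \eqref{eq:sevenfifths}, this shows that Lemma~\ref{lem:cubic} applies, with $d\asymp\delta$.

Pass to a subsequence along which $h$ tends to a chart $h_\infty$, the polynomial $q$ tends to $q_\infty\ne0$, and
\[
 Z(\tilde H)/Z(H)\to A,\qquad\mu_H\to\zeta,\qquad\mu_{\tilde H}\to\tilde\zeta.
\]
The function $u=q_\infty(\re h_\infty)$ is continuous on $X$, and $|u|\le C\delta\le\frac14$. The measure $\zeta$ is carried by $\{\im h_\infty=0\}$. On this set $u$ has at most three zeros, because $h_\infty$ is injective. By (T3), each point has $\zeta$-measure at most $\frac14$. Hence $\zeta(\{u\ne0\})>0$.

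Let $w$ be drawn from $\mu_H$. By (T1), the word leading to $H^{[R^\eps]}$ determines $w$ up to $O(R^{-\eps})$. By (T2), the conditional law of $\im H(w)$ given this word tends to $\nu_\infty$ in mean. So the law of $(\im H(w),w)$ tends to $\nu_\infty\times\zeta$. In the same way, the corresponding law for $\tilde H$ tends to $\nu_\infty\times\tilde\zeta$.

Let $\chi$ be continuous with support in $[-\frac12,\frac12]\times X$. By \eqref{eq:cubic}, the function $w\mapsto\chi(\im\tilde H(w),w)$ eventually vanishes outside $\{|\im H|\le1\}$. We can therefore evaluate $Z(H)^{-1}\int\chi(\im\tilde H(w),w)\,d\mu(w)$ with either $\mu_H$ or $\mu_{\tilde H}$. In the limit,
\[
 \iint\chi(v+u(w),w)\,d\nu_\infty(v)\,d\zeta(w)=A\iint\chi(v,w)\,d\nu_\infty(v)\,d\tilde\zeta(w).
\]
Put $\Psi(x)=\int\psi(v+x)\,d\nu_\infty(v)$. Taking $\chi=\psi(v)g(w)$ and then $\chi=\psi(v-u(w))g(w)$, for arbitrary continuous $g$, we obtain
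\[
 \Psi(u)\,d\zeta=A\Psi(0)\,d\tilde\zeta\qquad\text{and}\qquad\Psi(0)\,d\zeta=A\Psi(-u)\,d\tilde\zeta.
\]
Thus $\Psi(u)\Psi(-u)=\Psi(0)^2$ holds $\zeta$-almost everywhere. By the inequality of arithmetic and geometric means, there is $x$ with $0<|x|\le C\delta$ and $\Psi(x)+\Psi(-x)\ge2\Psi(0)$. Letting $\delta\to0$ gives $\Psi''(0)\ge0$.
\end{proof}

It remains to decompose a blow-up into steady charts.

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $\nu_k\in\mathcal M(R_k)$ tend to $\nu$, and let $\psi$ be as in Lemma~\ref{lem:convex}. We claim that $\int\psi''\,d\nu\ge0$. Suppose not. Then $\nu_k([-1,1])$ is bounded away from zero and infinity for large $k$. Write $\nu_k=\sum_Gc_G(\im G)_*\mu$, choose $G$ at random with probability proportional to $c_GZ(G)$, and run its chain. There is $c_2>0$ such that $\E\int\psi''\,d\nu_G\le-2c_2$ for all large $k$.

Let $N$ be a large integer. Choose $N\le r_0<r_1<\cdots<r_N$, independently of $k$, growing so fast that $|G^{[r_j]}|^\eps\ge r_{j-1}$ whenever $|G|>r_N$. Let $k$ be large in terms of $r_N$. Martingale increments are orthogonal in $L^2[-1,1]$, so for some $j$,
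\[
 \E\|\nu_{G^{[r_{j-1}]}}-\nu_{G^{[r_j]}}\|^2\le2/N.
\]
We estimate three probabilities for the random chart $H=G^{[r_j]}$.

First, the chart $H^{[|H|^\eps]}$ is reached no later than $G^{[r_{j-1}]}$. So with probability at least $1-2N^{-1/2}$, the chain started at $H$ satisfies
\[
 \E\|\nu_{H^{[|H|^\eps]}}-\nu_H\|^2\le N^{-1/2}.
\]
Second, \eqref{eq:doob} and the growth hypothesis give
\[
 \E\,Z(H)^{-1}\le\frac{\nu_k([-Cr_j,Cr_j])}{\nu_k([-1,1])}=O(r_j^{\alpha+\eps}).
\]
So $Z(H)\ge|H|^{-\alpha-2\eps}$ with probability $1-O(N^{-\eps})$. Third, by the martingale property, $\int\psi''\,d\nu_H\le-c_2$ with probability at least $c_2/\sup|\psi''|$.

For each large $N$, some chart has all three properties. These charts form a steady sequence, and a convergent subsequence contradicts Lemma~\ref{lem:convex}. The claim follows.

Dilations of $\nu$ are again blow-ups with the same growth, so $\nu''\ge0$ on all of $\R$ in the sense of distributions. Hence $\nu$ has a nonnegative convex density. Since $\nu([-r,r])=o(r^2)$, this density is constant.
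\end{proof}

\section{Stable slices and projections}\label{sec:slices}

We apply Theorem~\ref{thm:flat} twice, first to identify $\alpha$ and then to carry a lower bound on mass through all scales. The main theorems follow in Section~\ref{sec:proofs}, and Section~\ref{sec:example} discusses the hypothesis on the type.

\subsection{Propagation of flatness}

The first application is to strips of extremal mass.

\begin{lemma}\label{lem:alpha}
Every good system has $\alpha=1$.
\end{lemma}

\begin{proof}
Otherwise choose $b$ with $\alpha<b<\min\{1,\alpha+\eps\}$. The numbers $M(n)=2^{bn}\sup_{|G|=2^n}Z(G)$ are unbounded, so $M(n)=\max_{k\le n}M(k)$ for infinitely many $n$. For each such $n$, choose $G$ of size $2^n$ with $Z(G)\ge\frac12M(n)2^{-bn}$. The measure $(\im G)_*\mu/Z(G)$ gives mass one to $[-1,1]$, and mass at most $2^{bj+1}$ to $[-2^j,2^j]$ for $0\le j\le n$. A subsequential limit is a nonzero blow-up with growth $O(r^b)$. As $b<1$, this contradicts Theorem~\ref{thm:flat}.
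\end{proof}

Theorem~\ref{thm:flat} therefore tolerates growth slightly faster than linear, while its conclusion gives linear growth. This margin closes an induction over the scales.

\begin{proposition}\label{prop:slices}
Let $\Phi$ be a good system, and let $0<\tau<s-1$. There is $\eta>0$ such that for every chart $G$ of size one there is an interval $E$ of length $\eta$ with $\dimh(X\cap F^{-1}(y))\ge\tau$ for all $y\in E$ and all $F\colon X\to\R$ satisfying $\|F-\im G\|_{\mathrm{Lip}}\le\eta$.
\end{proposition}

\begin{proof}
Fix $b$ with $1<b<\min\{1+\eps,s-\tau\}$. Let $\mathcal W$ be any finite set of words with $\sum_{\iii\in\mathcal W}r_\iii^\tau\le\eta$, and put $Y=X\setminus\bigcup_{\iii\in\mathcal W}X_\iii$. We find an interval $E$, depending only on $G$, such that the compact set $Y$ meets $F^{-1}(y)$ for every $y\in E$. This suffices. Indeed, the sets $X_\iii$ are open in $X$, and every subset of $X$ of diameter at most $d$ lies in one with $r_\iii\le Cd$. So the compact set $X\cap F^{-1}(y)$ will have positive $\tau$-dimensional Hausdorff measure.

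Put $m(n)=\mu(Y\cap\{|F-y|\le2^{-n}\})$. Call $n$ \emph{controlled} if
\[
 m(n)\ge\tfrac18\,2^{-bn}\qquad\text{and}\qquad m(n-j)\le16\cdot2^{bj}m(n)\quad\text{for }0\le j\le n.
\]
We claim that there are $n_0$ and $\eta_0>0$, independent of $G$, $F$, $y$, and $\mathcal W$, such that
\begin{equation}\label{eq:step}
 m(n+1)\ge2^{-b}m(n)
\end{equation}
whenever $\eta\le\eta_0$ and $n\ge n_0$ is controlled. Note that \eqref{eq:step} makes $n+1$ controlled as well.

Suppose that the claim fails along a sequence of data with $n\to\infty$ and $\eta\to0$. The images of $\mu|_Y/m(n)$ under $2^n(F-y)$ have a vague subsequential limit $\nu\ne0$ with growth $O(r^b)$. We check that $\nu$ is a blow-up. Choose integers $K\le n$ with $K\to\infty$ and $\eta2^{bK}\to0$. Restore to $Y$ the sets that were removed by words $\iii\in\mathcal W$ with $r_\iii<2^{K-n}$ alone. By \eqref{eq:mass}, the added mass is at most $\eta2^{b(K-n)}=o(m(n))$, so the limit is unchanged. The enlarged set is a disjoint union of sets $X_\jjj$ with $r_\jjj\asymp2^{K-n}$. On each of them, $2^n(F-y)\circ\fii_\jjj$ equals $\im(2^nG_\jjj)$ plus a constant, up to an error $O(\eta2^K)$. This error does not affect the limit either, and $|2^nG_\jjj|\asymp2^K$. Hence $\nu$ is a blow-up. By Theorem~\ref{thm:flat} and Lemma~\ref{lem:alpha}, it is a multiple of Lebesgue measure. So $m(n+1)/m(n)\to\frac12>2^{-b}$, a contradiction. This proves the claim.

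It remains to find one controlled scale. The numbers
\[
 M(k)=2^{bk}\max_y\mu(\{|\im G-y|\le2^{-k}\})
\]
satisfy $c2^{(b-1)k}\le M(k)\le2^{bk}$. Choose $n_1$ with $c2^{(b-1)n_1}>2^{bn_0}$. The maximum $M$ of $M(k)$ over $0\le k\le n_1$ is then at least one. It is attained at some $k=n+1>n_0$, and at some point $y_0$. Put $\eta=\min\{\eta_0,2^{-bn_1-3}\}$, and let $E$ be the interval of length $\eta$ centered at $y_0$. For $y\in E$, the set $\{|F-y|\le2^{-n}\}$ contains $\{|\im G-y_0|\le2^{-n-1}\}$. Since $\mu(X\setminus Y)\le\eta$, we get
\[
 m(n)\ge M2^{-b(n+1)}-\eta\ge\tfrac18M2^{-bn}.
\]
For $0\le j\le n$ we also have
\[
 m(n-j)\le\mu(\{|\im G-y|\le2^{j-n+1}\})\le2M2^{-b(n-j)}.
\]
Thus $n$ is controlled, and by \eqref{eq:step} so is every larger integer. In particular $m(k)>0$ for all $k$, and $Y$ meets $F^{-1}(y)$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}

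Both theorems on self-conformal sets come from applying Proposition~\ref{prop:slices} to a good subsystem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:good}, there is a good subsystem with $s>1+\tau$, and its attractor is contained in $X$. The affine change of coordinates affects only the value of $\eta$. Apply Proposition~\ref{prop:slices} to the charts $G(z)=ez$, $e\in\T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:image}]
Fix $0<\tau<\dimh(X)-1$, and let $X'\subseteq X$ be the attractor of a good subsystem with $s>1+\tau$. Let $z_0\in X$ be a point near which $F$ is $\mathcal C^1$ with nonzero gradient. Write $F(z)=\im(az)+f(z)$, where $a\ne0$ and $\nabla f(z_0)=0$. Let $\fii$ be a long composition of the original generators with $z_0\in\fii(X)$. It is a chart by Lemma~\ref{lem:regular}.

On $X'$, the function $(F\circ\fii)/|a\fii'(0)|$ is the imaginary part of a chart of size one, plus a function whose Lipschitz norm tends to zero as the length of $\fii$ grows. Proposition~\ref{prop:slices} thus gives intervals, arbitrarily close to $F(z_0)$, on which $\dimh(X\cap F^{-1}(y))\ge\tau$. The interior in $\R$ of the set of such $y$ is therefore a dense subset of $F(X)$. This proves the first assertion. Letting $\tau$ increase to $\dimh(X)-1$ along a sequence proves the second.
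\end{proof}

For Julia sets, it remains to exclude M\"obius type.

\begin{proof}[Proof of Theorem~\ref{thm:julia}]
The set $J$ is a totally disconnected mixing conformal repeller of $f(z)=z^2+c$. We use the standard theory of such repellers \cite{PU}.

If $\dimh(J)\le1$, then $J$ has finite length. At every scale, each point of $J$ is surrounded by an annulus of fixed modulus that misses $J$. So $J$ has no density points on any rectifiable curve, and is purely unrectifiable. Besicovitch's projection theorem \cite[Theorem~18.1]{Mattila} gives the conclusion.

Let $\dimh(J)>1$, and let $B$ be a small disc centered at a point of $J$. For large $n$, the branches of $f^{-n}$ that map $\overline B$ into $B$ form a conformal iterated function system. By Bowen's formula, its attractor is a subset of $J\cap B$ of dimension greater than one. By Theorem~\ref{thm:image}, it suffices to show that this system is not of M\"obius type.

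Suppose that it is, and let $h_1,h_2$ be the Koenigs maps of two branches. Their inverses extend to the Poincar\'e functions $P_1,P_2$, which are transcendental entire functions. Since $S_{h_1}=S_{h_2}$, we have $P_1=P_2\circ M$ for a M\"obius map $M$. A finite pole of $M$ would be an essential singularity of $P_1$, so $M$ is affine. Hence
\[
 f^n\circ P_1=P_1\circ A_1=P_1\circ A_2
\]
for two expanding affine maps $A_1,A_2$ with distinct fixed points. The closed set $P_1^{-1}(J)$ is invariant under the group generated by $A_1$ and $A_2$, and this group contains arbitrarily short nonzero translations. So $P_1^{-1}(J)$ contains a line, which is impossible because $J$ is totally disconnected.
\end{proof}

\subsection{An example and a question}\label{sec:example}

An arbitrarily small non-linearity in a single generator is enough to produce intervals in all projections.

\begin{example}\label{ex:corner}
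For $|a|\le\frac1{100}$, consider on $\D$ the maps
\[
 \fii_0(z)=\tfrac3{10}z+az^2+\tfrac12,\qquad\fii_k(z)=\tfrac3{10}z+\tfrac12i^k\quad(k=1,2,3).
\]
They are injective, their images are disjoint, and their derivatives have modulus at least $\frac{28}{100}>\frac14$. Hence $\dimh(X)>1$. If $a=0$, then the projection of $X$ to the diagonal is generated by two similarities of ratio $\frac3{10}$, so it has zero length. If $a\ne0$, then the dual map of $\fii_1$ fixes the zero function and that of $\fii_0$ does not. The system is then not of M\"obius type, and every projection of $X$ is the closure of its interior.
\end{example}

For a M\"obius system the pulled-back lines are circles. The third component of the jet then carries no information, and the count in Proposition~\ref{prop:pair} is not available.

\begin{question}\label{q:mobius}
Does Theorem~\ref{thm:main} hold for systems of M\"obius type that are not conjugate to self-similar systems? In particular, does it hold for limit sets of Schottky groups of dimension greater than one?
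\end{question}

\end{document}
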